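# Aging of Glauber dynamics in a logarithmically correlated potential, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A particle moves on $\mathbb Z^d$ by the Metropolis rule, the heat-bath rule or any similar rule, in a Gaussian potential with logarithmic correlations. We determine how it divides its time among traps, for all $d\ge1$ and all inverse temperatures $\beta$ above the static freezing point $\beta_c$. The fraction of its life spent outside the trap it presently occupies converges to the Generalized Arcsine Law with parameter $\beta_c/\beta$. Jointly, the fractions spent in all traps are asymptotically Poisson–Dirichlet. For $\beta\le\beta_c$ no vertex receives a positive fraction of the time, so the dynamical and the static glass transitions coincide. The results hold in infinite volume as $t\to\infty$, and cover the pinned Gaussian Free Field in the plane.

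## 1. Introduction

### 1.1. Model and statement of aging

Let $d\ge1$ and let $h=(h_x:x\in\mathbb Z^d)$ be a centered Gaussian field with $h_0=0$ and
$$\mathbf E(h_x-h_y)^2=\int_{[-\pi,\pi]^d}|e^{i\omega\cdot x}-e^{i\omega\cdot y}|^2f(\omega)\,d\omega .$$
We assume that $f$ is even, that $|\omega|^df(\omega)$ is bounded away from $0$ and $\infty$, and that
$$s_d|\omega|^df(\omega)\to g\in(0,\infty)\qquad\text{as }\omega\to0, \tag{1.1}$$
where $s_d$ is the area of the unit sphere ($s_1=2$). As shown in Section 4, this gives
$$\mathbf E(h_x-h_y)^2=(2g+o(1))\log|x-y|. \tag{1.2}$$
The basic example is $f\propto(\sum_i(1-\cos\omega_i))^{-d/2}$. For $d=2$ it is the discrete Gaussian Free Field (DGFF) pinned at the origin, with $g=2/\pi$ in the usual normalization.

Given $h$, let $X=(X_t:t\ge0)$ start at $0$ and jump from $x$ to each neighbor $y$ at rate $w(\beta(h_y-h_x))$. Here $\beta>0$, and $w:\mathbb R\to(0,\infty)$ is any non-decreasing function with
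$$w(s)=e^sw(-s). \tag{1.3}$$
The choices $\min(1,e^s)$, $e^s/(1+e^s)$ and $e^{s/2}$ give the Metropolis, heat-bath and symmetric dynamics. All are reversible for the weights $e^{\beta h_x}$. We write $\mathbf P$ for the joint law of the field and the walk, and set
$$\beta_c:=\sqrt{2d/g},\qquad \alpha:=\beta_c/\beta,\qquad \mathrm{Asl}_\alpha(v):=\frac{\sin\alpha\pi}{\pi}\int_0^vu^{\alpha-1}(1-u)^{-\alpha}du\quad(\alpha<1).$$

Call a radius $r=r(t)$ *admissible* if $r\to\infty$ and $\log r=o(\log t)$. The time that the walk has spent in its present trap is
$$A_t:=\int_0^t\mathbf 1_{\{|X_s-X_t|\le r\}}\,ds .$$

**Theorem 1.1 (Aging).** *Let $d\ge1$ and $\beta>\beta_c$, and let $r$ be admissible. For every $v\in[0,1]$,*
$$\lim_{t\to\infty}\mathbf P\big(A_t\ge(1-v)t\big)=\mathrm{Asl}_\alpha(v).$$
*In particular,*
$$\lim_{t\to\infty}\frac1t\int_0^t\mathbf P\big(|X_s-X_t|\le r\big)\,ds=1-\frac{\beta_c}{\beta}. \tag{1.4}$$

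Since $r$ may diverge arbitrarily slowly, one may also use a fixed radius and send it to infinity after $t$.

To describe all traps at once, we sample the trajectory. Let $U_2,U_3,\dots$ be independent and uniform on $[0,1]$, and put $U_1=1$. Join $i,j\in[N]=\{1,\dots,N\}$ if $|X_{U_it}-X_{U_jt}|\le r$. Let $\Pi_N(t,r)$ be the partition of $[N]$ into connected components.

**Theorem 1.2 (Poisson–Dirichlet statistics).** *Under the same assumptions, for every partition $\mathfrak p$ of $[N]$ with $\ell$ blocks,*
$$\lim_{t\to\infty}\mathbf P\big(\Pi_N(t,r)=\mathfrak p\big)=\mathrm{PD}_\alpha(\mathfrak p):=\frac{\alpha^{\ell-1}(\ell-1)!}{(N-1)!}\prod_{b\in\mathfrak p}\prod_{j=1}^{|b|-1}(j-\alpha).$$

This is the sampling formula of the Poisson–Dirichlet law with parameters $(\alpha,0)$ [19, Chapter 3]. Thus the occupation fractions of the traps follow that law, and the present trap is a size-biased pick among them.

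The last result locates the transition exactly. Let $\ell^*_t:=\max_x\int_0^t\mathbf 1_{\{X_s=x\}}ds$.

**Theorem 1.3 (Sharpness).** *Let $\theta>0$.*

1. *If $\beta>\beta_c$, then $\liminf_{t\to\infty}\mathbf P(X_{(1+\theta)t}=X_t)>0$, although $\mathbf P(|X_t|\le t^c)\to0$ for some $c>0$.*
2. *If $\beta\le\beta_c$, then $\mathbf P(X_{(1+\theta)t}=X_t)\to0$, and $\ell_t^*/t\to0$ in probability.*

### 1.2. The trapping landscape

By rescaling $h$, $\beta$ and time, we assume from now on that $g=1$ and $w(0)=1$. Put
$$n:=\log t,\qquad \Lambda:=[-t^2,t^2]^d\cap\mathbb Z^d .$$
By (1.3), $w(s)\le e^{|s|}$, so with high probability (w.h.p.) all jump rates in $\Lambda$ are at most $e^{C\sqrt n}$. Up to time $t^{3/2}$ the walk therefore agrees w.h.p. with the *confined* walk, whose jumps out of $\Lambda$ are suppressed. We work with the confined walk.

#### 1.2.1. Depth and slope

Let $\lambda=a/t$, where $a>0$ is an arbitrary constant. Let $\Gamma_1<\Gamma_2<\dots$ be the points of an independent Poisson process of rate $\lambda$, and put $Y_i:=X_{\Gamma_i}$. Given $h$, this is a Markov chain started from $Y_0=0$. Denote its kernel by $p(x,y)$ and set
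$$p(y):=p(0,y),\qquad q(y):=p(y,y).$$
We call $q(y)$ the *depth* of $y$. It is of order one when $y$ holds the walk for a time of order $t$.

For finitely supported $\varphi:\mathbb Z^d\to\mathbb R$, let $\xi(\varphi)$ be the linear functional of $h$ with
$$\mathbf E\,\xi(\varphi)(h_x-h_y)=\varphi(x)-\varphi(y).$$
It is constructed in Section 4. Fix a smooth, radial, radially non-increasing $\zeta:\mathbb R^d\to[0,1]$ which equals $1$ for $|x|\le1/2$ and $0$ for $|x|\ge1$. Write $\varphi^y:=\varphi(\cdot-y)$, and for $k\ge1$ set
$$\varphi_k(x):=\frac1k\int_0^k\zeta(e^{-s}x)\,ds,\qquad \xi_k(y):=\xi(\varphi_k^y).$$
Then $\varphi_k$ is non-decreasing in $k$, and
$$0\le\varphi_k\le1=\varphi_k(0),\qquad\varphi_k(x)=0\ \text{ if }|x|\ge e^k,\qquad1-\varphi_k(x)\le\frac{\log(2|x|)}k\ \text{ if }x\ne0. \tag{1.5}$$
We call $\xi_k(y)$ the *slope* at $y$ on scale $k$. To leading order, $k\xi_k(y)$ is the height of $y$ above the mean of the field on the ball of radius $e^k$ around it.

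#### 1.2.2. Trapping landscape results

The central estimate of the paper is the following.

**Theorem 1.4 (Shallow vertices are negligible).** *If $\beta>\beta_c$ and $0<\gamma<1-\alpha$, then $\mathbf E\,q(Y_1)^{-\gamma}\le t^{o(1)}$.*

In the next statements $m:=\varepsilon n$, where $\varepsilon=\varepsilon(d,\beta)>0$ is fixed in Subsection 2.2.

**Theorem 1.5 (The slope freezes).** *If $\beta>\beta_c$ and $k\in\{m/2,m\}$, then $\xi_k(Y_1)\to\beta_c$ in $L^1$.*

**Theorem 1.6 (Traps are isolated and deep).** *If $\beta>\beta_c$, then*
$$\lim_{R\to\infty}\limsup_{t\to\infty}\mathbf P\big(R\le|Y_2-Y_1|\le e^{m/2}\big)=0, \tag{1.6}$$
*and $1/q(Y_1)$ is tight as $t\to\infty$.*

**Theorem 1.7 (No traps outside the glassy phase).** *If $\beta\le\beta_c$, then $\mathbf E\,q(Y_1)\to0$.*

### 1.3. Interpretation and context

Carpentier and Le Doussal [9] predicted that a particle in a logarithmically correlated potential has a glass transition at $\beta_c$ in every dimension. The static part of this prediction is now well understood. For $\beta>\beta_c$ the Gibbs measure has Poisson–Dirichlet weights; see [1, 6, 18], and [16] for general fields in all dimensions. Castillo and Le Doussal [10] asked whether the transition has a dynamical counterpart. They found one at the same temperature for $d=1$, and argued for one in $d=2$.

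The closest rigorous work, and our starting point, is that of Cortines, Louidor, Ma and Svejda [12]. Following the equilibrium study [11], they prove arcsine aging for a walk on a two-dimensional torus with the DGFF as potential. There the field acts only on the holding times, so the path is that of a simple random walk, and the observation time is within a power of $\log N$ of the equilibration time. They pose three problems: dynamics governed by energy differences, shorter time scales, and infinite volume. The model above has all three features.

For such dynamics the path itself is a random walk among log-correlated conductances. For the planar DGFF, Biskup, Ding and Goswami [5] found the exponents of the return probability and of the mean exit time, and Ding and Wang [14] proved tightness at high temperature. Armstrong, Bou-Rabee and Kuusi [2] obtained a scaling limit for the corresponding diffusion in all $d\ge2$, at weak disorder. We know of no earlier aging theorem for these dynamics. Our proof uses no planarity, homogenization or scaling limit, and does not need to know how far the walk travels.

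If a walk never returns to a trap it has left, then $A_t\ge(1-v)t$ says, asymptotically, that $X_{vt}$ and $X_t$ lie in the same trap. In that case the formula of Theorem 1.1 is the two-time arcsine law of [3, 7, 12]. Here returns are to be expected, as in the one-dimensional trap model [15], and the occupation time is the form in which the law persists. By (1.4), the two-time correlation has the same integral as in Bouchaud's model. For occupation times in trap models with independent depths, see [8].

Three ideas in the proof have known sources. Deriving Poisson–Dirichlet statistics from Gaussian integration by parts goes back to Ghirlanda and Guerra [17], and was carried out for log-correlated Gibbs measures by Arguin and Zindy [1]. In Proposition 2.2, observation times replace their replicas. Step 1 in the proof of Theorem 1.4 is a relative of the bound of Cugliandolo, Dean and Kurchan [13], who control an out-of-equilibrium response by the entropy production. Truncating the thickness of the field scale by scale is standard for multiplicative chaos [4].

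### 1.4. Heuristics

Raise the field around $y$ by $s\varphi^y_k$. If the walk is in local equilibrium there, $p(y)$ is multiplied by $e^{\beta s}$, and $q(y)$ by at most that. Under the weights $p(y)q(y)^{-\gamma}$, the slope at $y$ is then at least $\beta(1-\gamma)$.

For $\gamma<1-\alpha$ this exceeds $\beta_c$, and vertices that steep are very sparse. The total entropy production of the walk is only $O(\log t)$. Because of the sparsity, few steep vertices can be charged for the same part of it. If the total weight were a power of $t$, this would force local equilibrium on a larger scale, and so steepness on that scale too. Continuing, we would find in $\Lambda$ a vertex steeper than any it contains. This is Theorem 1.4.

The slope is therefore at most $\beta_c$ on small scales. It cannot be less, since a much higher vertex would then be nearby. On the other hand, integration by parts shows that the mean slope is $\beta$ times the probability that $Y_1$ and $Y_2$ lie in different traps. This yields (1.4).

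### 1.5. Open questions

We do not prove that $\mathbf P(|X_{(1+\theta)t}-X_t|\le r)$ converges for each fixed $\theta$, nor that its upper limit vanishes as $\theta\to\infty$. We expect both, with a limit different from $\mathrm{Asl}_\alpha(1/(1+\theta))$. We also expect that two independent walks in the same field occupy the same trap with non-vanishing probability. These questions seem to require information on effective resistances, which our method avoids.

### 1.6. Paper outline and general notation

Section 2 derives Theorems 1.1–1.3 from the results of Subsection 1.2. Those are proved in Section 3, which uses from Section 2 only the set-up of Subsection 2.2. Section 4 contains the estimates on the field, and the appendix those on reversible chains. Constants $C,c$ may change from line to line and never depend on $t$.

## 2. Aging

### 2.1. High-level proof

The two propositions below assume $\beta>\beta_c$. The first says that laws vary slowly in time.

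**Proposition 2.1.** *For fixed $N$, let $V_t:=(h,X_{U_1t},\dots,X_{U_Nt})$. Then*
$$\lim_{\delta\downarrow0}\limsup_{t\to\infty}\sup_{t\le t'\le(1+\delta)t}d_{\rm TV}(V_t,V_{t'})=0.$$

For the second, fix an admissible $r$. For a partition $\mathfrak p$ of $[N]$ put $\Phi_t(\mathfrak p;s):=\mathbf P(\Pi_N(s,r(t))=\mathfrak p)$. Let $\mathfrak p^b$ be obtained by adding $N+1$ to the block $b$, and $\mathfrak p^\emptyset$ by adding it as a singleton.

**Proposition 2.2.** *For every $a>0$ and every block $b\in\mathfrak p$,*
$$N\,\mathbf E\Phi_t(\mathfrak p^b;\Gamma_{N+1})=(|b|-\alpha)\,\mathbf E\Phi_t(\mathfrak p;\Gamma_N)+o(1). \tag{2.1}$$
*Moreover,*
$$\sum_{b\in\mathfrak p\cup\{\emptyset\}}\mathbf E\Phi_t(\mathfrak p^b;\Gamma_{N+1})=\mathbf E\Phi_t(\mathfrak p;\Gamma_{N+1})+o(1). \tag{2.2}$$

*Proof of Theorem 1.2.* We show by induction on $N$ that $\Phi_t(\mathfrak p;st)\to\mathrm{PD}_\alpha(\mathfrak p)$ for every $s>0$. The case $N=1$ is trivial.

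Assume the claim for $N$. By bounded convergence, the expectations on the right of (2.1) and (2.2) tend to $\mathrm{PD}_\alpha(\mathfrak p)$. The numbers $\mathrm{PD}_\alpha(\cdot)$ satisfy the same two recursions. Hence $\mathbf E\Phi_t(\mathfrak p';\Gamma_{N+1})\to\mathrm{PD}_\alpha(\mathfrak p')$ for all partitions $\mathfrak p'$ of $[N+1]$ and all $a>0$.

By Proposition 2.1, the functions $s\mapsto\Phi_t(\mathfrak p';st)$ are asymptotically equicontinuous on compact subsets of $(0,\infty)$. Any subsequential limit $\Phi$ is bounded and continuous, and
$$\int_0^\infty\big(\Phi(s)-\mathrm{PD}_\alpha(\mathfrak p')\big)s^Ne^{-as}\,ds=0\qquad\text{for all }a>0.$$
Uniqueness of Laplace transforms gives $\Phi\equiv\mathrm{PD}_\alpha(\mathfrak p')$. ∎

*Proof of Theorem 1.1.* The moment $\mathbf E(A_t/t)^N$ lies between the probabilities that $\Pi_{N+1}(t,r/N)$ and $\Pi_{N+1}(t,r)$ have a single block. Both tend to $\prod_{j=1}^N(j-\alpha)/j$. These are the moments of the $\mathrm{Beta}(1-\alpha,\alpha)$ law, so $1-A_t/t$ has the limiting distribution function $\mathrm{Asl}_\alpha$. The case $N=1$ is (1.4). ∎

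*Proof of Theorem 1.3.* Take $a=1$. Let $P_s(x,y)$ be the transition probabilities of the confined walk given $h$.

(1) Let $S\subset\Lambda$ depend on $h$ and $t$, and let $\delta\le1$. Averaging over $t'\in[t,(1+\delta)t]$, where the density of $\Gamma_1$ is at least $e^{-2}/t$, gives
$$\mathbf P(X_t\in S)\le\sup_{t'}d_{\rm TV}(V_t,V_{t'})+e^2\delta^{-1}\mathbf P(Y_1\in S). \tag{2.3}$$
So $1/q(X_t)$ is tight, by Theorem 1.6 and Proposition 2.1. By Lemma 2.4 below, $1/P_{\theta t}(X_t,X_t)$ is tight as well, which is the first claim.

The variance of $\xi_m(y)$ is $O(1/n)$ by Lemma 3.1. For small $c$, therefore, w.h.p. no $y$ with $|y|\le t^c$ has $\xi_m(y)\ge\beta_c/2$. Theorem 1.5 and (2.3) give the second claim.

(2) Comparing the densities of the observation times, and using Theorem 1.7,
$$\mathbf E(\ell^*_t/t)^2\le\mathbf P(X_{U_2t}=X_{U_3t})\le2e\,\mathbf P(Y_1=Y_2)=2e\,\mathbf Eq(Y_1)\to0 .$$
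Since $P_s(y,y)$ is non-increasing in $s$, we also get $\theta t\,\mathbf P(X_{(1+\theta)t}=X_t)\le\mathbf E\ell^*_{(1+\theta)t}=o(t)$. ∎

### 2.2. Key dynamical lemmas

**The network.** Put $\pi_x:=e^{\beta h_x}$. Give a lattice edge $e=\{x,y\}$ of $\Lambda$ the conductance $c_e:=\pi_xw(\beta(h_y-h_x))$, which is symmetric by (1.3). Join each $x\in\Lambda$ to an extra vertex $\dagger$ by a *ground edge* of conductance $\lambda\pi_x$. Functions on $\Lambda$ are extended by $0$ at $\dagger$. Let
$$\mathcal E(u,u'):=\sum_ec_e\nabla_eu\,\nabla_eu',$$
where the sum runs over edges of both kinds. Let $G$ be the symmetric kernel with $\mathcal E(G(\cdot,y),u)=u(y)$ for all $u$. Then
$$p(x,y)=\lambda\pi_yG(x,y)=\psi_y(x)\,q(y),\qquad\psi_y(x):=G(x,y)/G(y,y). \tag{2.4}$$
Here $\psi_y(x)$ is the probability that the walk from $x$ hits $y$ before time $\Gamma_1$. By the strong Markov property, $\psi_z(x)\psi_y(z)\le\psi_y(x)$.

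**Derivatives.** Write $\partial_\varphi F(h):=\frac d{ds}F(h+s\varphi)|_{s=0}$. For functions $F$ of the increments of $h$, the Cameron–Martin formula and Gaussian integration by parts read
$$\mathbf EF(h+s\varphi)=\mathbf E\big[F(h)\,e^{s\xi(\varphi)-s^2\operatorname{Var}\xi(\varphi)/2}\big],\qquad\mathbf E[\xi(\varphi)F]=\mathbf E[\partial_\varphi F]. \tag{2.5}$$
For fixed $t$, every $F$ that we differentiate is a locally Lipschitz function of finitely many Gaussian variables. It and its derivatives grow at most exponentially, so (2.5) applies.

By (1.3), both $\log w(s)$ and $s-\log w(s)$ are non-decreasing. Hence, for a lattice edge $e=\{x,y\}$, the conductance $c_e$ lies between $\pi_x$ and $\pi_y$. Also $\partial_\varphi c_e=\beta\varphi_ec_e$ almost everywhere, with $\varphi_e$ between $\varphi(x)$ and $\varphi(y)$. For the ground edge at $x$ this holds with $\varphi_e=\varphi(x)$. Setting $\mathcal E_\varphi(u,u'):=\sum_e\varphi_ec_e\nabla_eu\nabla_eu'$, we obtain
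$$\partial_\varphi G(x,x')=-\beta\,\mathcal E_\varphi\big(G(x,\cdot),G(x',\cdot)\big). \tag{2.6}$$
In particular, if $0\le\varphi\le1$, then
$$-\beta\le\partial_\varphi\log G(y,y)\le0,\qquad-\beta\le\partial_\varphi\log q(y)\le\beta\varphi(y). \tag{2.7}$$

**A cutoff.** With $m=\varepsilon n$, let
$$B_y:=\{z\in\Lambda:|z-y|_\infty\le3e^m\},\qquad\rho(y):=\frac1{G(y,y)}\sum_{e\subset B_y}c_e^{-1},$$
where the sum is over lattice edges. Fix $\varepsilon>0$ so small that

- $\beta(\beta_c+1)\varepsilon\le1/4$ and $d\varepsilon<1/8$;
- w.h.p., $\beta|h_z-h_y|\le n/8$ for all $y\in\Lambda$ and $z\in B_y$.

The second requirement can be met by (1.2) and a union bound. On its event, $\rho(y)\le\lambda t^{1/4}/q(y)$ for all $y$.

Let $\kappa(y):=\kappa_0(n^{-1}\log\rho(y))$, where $\kappa_0:\mathbb R\to[0,1]$ is smooth, equals $1$ on $(-\infty,-1/2]$ and vanishes on $[-1/3,\infty)$. Then
$$\kappa(y)>0\Rightarrow\rho(y)\le t^{-1/3},\qquad|\partial_\varphi\kappa(y)|\le C/n\ \text{ if }0\le\varphi\le1, \tag{2.8}$$
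$$\text{w.h.p., }\ \kappa(y)=1\text{ for all }y\text{ with }q(y)\ge t^{-1/5}. \tag{2.9}$$

The next two lemmas are deterministic and are proved in the appendix.

**Lemma 2.3 (Local equilibrium).** *Suppose that $\rho(y)\le1/2$. Then $\psi_y\ge1/2$ on $B_y$. If moreover $0\le\varphi\le1$ is supported within distance $e^m$ of $y$, then for all $x,x'\in\Lambda$,*
$$\Big|\partial_\varphi p(x,x')-\beta\varphi(x')p(x,x')+\beta\sum_z\varphi(z)p(x,z)p(z,x')\Big|\le4\beta\rho(y)\,p(x,x').$$

**Lemma 2.4 (Deep vertices).** *The function $s\mapsto P_s(y,y)$ is non-increasing. For $0<s\le s'$,*
$$P_s(y,y)\ge\Big(\frac{q(y)}2\Big)^{1+2\lambda s/q(y)},\qquad d_{\rm TV}\big(P_s(y,\cdot),P_{s'}(y,\cdot)\big)\le\frac{5(s'-s)}{s\,P_s(y,y)}.$$

**Remark 2.5.** For fixed $i<j$, the density of $(\Gamma_i,\Gamma_j-\Gamma_i)$ is at most a constant times the density that $(\Gamma_1,\Gamma_2-\Gamma_1)$ has at rate $\lambda/2$. Also $q(y)$ is non-decreasing in $\lambda$, by Lemma 2.4. Since $a$ is arbitrary, each of Theorems 1.4–1.6 implies its own version with $Y_i,Y_j$ in place of $Y_1,Y_2$. In particular, Theorem 1.4 and (2.9) show that $\kappa(Y_j)=1$ w.h.p. for each $j$ when $\beta>\beta_c$.

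### 2.3. Proofs of the high-level statements

*Proof of Proposition 2.1.* Let $N=1$ first. The event $\Gamma_1\le t/2$ has probability $1-e^{-a/2}$. On it, and given $(h,\Gamma_1,Y_1)$, the laws of $X_t$ and $X_{t'}$ are within $10\delta/P_t(Y_1,Y_1)$ in total variation, by Lemma 2.4. By that lemma and Theorem 1.6, $1/P_t(Y_1,Y_1)$ is tight. Let $t\to\infty$, then $\delta\downarrow0$, then $a\to\infty$.

For general $N$, the laws of $(U_it')_i$ and $(U_it+t'-t)_i$ are within $N\delta$ of each other. So, up to that error, $V_{t'}$ is the vector $V_t$ computed from the shifted path $X_{\cdot+t'-t}$. Outside an event of probability $N\eta$ all $U_i$ exceed $\eta$, and then only the path after time $\eta t$ matters. Apply the case $N=1$ at time $\eta t$, together with the Markov property, and let $\eta\downarrow0$ last. ∎

*Proof of Proposition 2.2.* Put $k=m/2$. By (1.6) and Remark 2.5, w.h.p. any two of $Y_1,\dots,Y_{N+1}$ are either within distance $r$ or more than $e^k$ apart. On this event, being within distance $r$ is an equivalence relation, which gives (2.2). On the same event, by (1.5),
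$$\varphi_k(Y_i-Y_j)=\mathbf 1_{\{|Y_i-Y_j|\le r\}}+o(1). \tag{2.10}$$

Let $F$ be the indicator of a deterministic subset of $\Lambda^N$, and let $j\le N$. For each $(y_1,\dots,y_N)$, apply (2.5) to $\kappa(y_j)\prod_{i\le N}p(y_{i-1},y_i)$ in the direction $\varphi_k^{y_j}$. Multiply by $F$ and sum. By Lemma 2.3, (2.8) and Remark 2.5,
$$\mathbf E\big[\xi_k(Y_j)\kappa(Y_j)F(Y)\big]=\beta\sum_{i=1}^N\mathbf E\big[\varphi_k(Y_i-Y_j)F(Y)\big]-\beta\sum_{i=1}^N\mathbf E\big[\varphi_k(Y_i-Y^{(i)}_j)F(Y^{(i)})\big]+o(1). \tag{2.11}$$
Here $Y=(Y_1,\dots,Y_N)$, and $Y^{(i)}$ is $(Y_1,\dots,Y_{N+1})$ with its $i$-th entry deleted. By Theorem 1.5, the left side equals $\beta_c\mathbf EF(Y)+o(1)$.

Give the last of the $N$ positions the label $1$, and distribute the labels $2,\dots,N$ among the others. Let $F$ indicate that the labels are partitioned as $\mathfrak p$, and let $j$ be a position whose label lies in $b$. Average (2.11) over the $(N-1)!$ labelings.

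Given $\Gamma_N$, the earlier Poisson points are uniform order statistics. Hence $\mathbf EF(Y)$ averages to $\mathbf E\Phi_t(\mathfrak p;\Gamma_N)$. By (2.10), the first sum on the right averages to $|b|$ times this, up to $o(1)$.

In the second sum give the deleted entry the label $N+1$. Every labeling of $N+1$ positions with the last one labeled $1$ then occurs exactly once. So that sum averages to $N\,\mathbf E\Phi_t(\mathfrak p^b;\Gamma_{N+1})+o(1)$. Dividing by $\beta$ gives (2.1). ∎

## 3. The trapping landscape

### 3.1. Local estimates for the field

We need three facts about $h$. They are proved in Section 4.

**Lemma 3.1.** *As $k\to\infty$:*

1. $\operatorname{Var}\xi_k(y)=(1+o(1))/k$;
2. *for each $c>0$, $\operatorname{Cov}(\xi_k(x),\xi_k(y))=o(1/k)$ uniformly in $|x-y|\ge ce^k$;*
3. *$\operatorname{Var}\big(h_x-h_y-k\xi_k(x)+k\xi_k(y)\big)=o(k)$ uniformly in $|x-y|\le e^k$.*

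**Lemma 3.2 (Steep vertices are sparse).** *Fix $\eta,\delta>0$ and $j\ge1$, and let $k_i:=i\delta n$. Let $M_j$ be the largest number of points, in a ball of radius $2e^{k_j}$, of the set*
$$\{y\in\Lambda:\xi_{k_i}(y)\ge\beta_c+\eta\ \text{ for all }1\le i<j\}.$$
*Then $\|M_j\|_{L^2}\le Ct^{C_1\delta}$, where $C_1$ depends only on $d$ and $\eta$.*

**Lemma 3.3 (High vertices are everywhere).** *Let $\eta>0$ and $k\in\{m/2,m\}$. W.h.p., for every $y\in\Lambda$ there is $x\in\Lambda$ with $|x-y|\le e^k$ and*
$$h_x-h_y\ge k\big(\beta_c-\xi_k(y)-\eta\big).$$

Given $\eta>0$, we denote by $\chi:\mathbb R\to[0,1]$ a smooth function which vanishes on $(-\infty,\beta_c+\eta]$ and equals $1$ on $[\beta_c+2\eta,\infty)$. We also write
$$W_y:=p(y)q(y)^{-\gamma},\qquad W:=\sum_{y\in\Lambda}W_y .$$

### 3.2. Negligibility of shallow vertices

*Proof of Theorem 1.4.* We must show that $\mathbf EW\le t^{o(1)}$.

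*Step 1: two energy bounds.* Let $v:=G(0,\cdot)$. For an edge $e=\{x,x'\}$ of either kind put $v_e:=v(x)+v(x')$. We claim that
$$I:=\sum_ec_e\frac{(\nabla_ev)^2}{v_e}\le1+\log\sum_{x\in\Lambda}\pi_x,\qquad\sum_ec_ev_e\big(\nabla_ep(\cdot,y)\big)^2\le2p(y)q(y). \tag{3.1}$$

The ground edges contribute $\sum_xp(x)=1$ to $I$. On a lattice edge, $(\nabla_ev)^2/v_e\le\nabla_ev\,\nabla_e\log v$. Use the defining property of $G$ with the function $\log v$ on $\Lambda$, and then Jensen's inequality. The lattice edges are seen to contribute at most
$$\log v(0)-\sum_xp(x)\log v(x)\le\log\sum_xp(x)\frac{v(0)}{v(x)}=\log\Big(\lambda v(0)\sum_x\pi_x\Big).$$
Since $\lambda v(0)=q(0)\le1$, the first bound follows.

For the second, one checks edge by edge that every $u$ satisfies
$$\sum_ec_ev_e(\nabla_eu)^2=2\mathcal E(u,vu)-\mathcal E(v,u^2).$$
Here $\mathcal E(v,u^2)=u(0)^2\ge0$. For $u=p(\cdot,y)$ we have $\mathcal E(u,vu)=\lambda\pi_yv(y)u(y)=p(y)q(y)$. This proves (3.1).

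Now let $S\subset\Lambda$ have at most $M$ points in any ball of radius $2e^k$. Each edge $e$ has $(\varphi_k^y)_e\neq0$ for at most $M$ points $y\in S$. Apply Cauchy–Schwarz to the sum over pairs $(y,e)$, and use (3.1) and $q^{1-2\gamma}\le q^{-\gamma}$:
$$\sum_{y\in S}q(y)^{-\gamma}\big|\mathcal E_{\varphi_k^y}(v,p(\cdot,y))\big|\le(MI)^{1/2}\Big(2\sum_yp(y)q(y)^{1-2\gamma}\Big)^{1/2}\le(2MIW)^{1/2}. \tag{3.2}$$

*Step 2: the first scale on which a vertex is not steep.* Define $\eta>0$ by $\beta(1-\gamma)=\beta_c+3\eta$. Fix $\delta>0$, and put $k_j=j\delta n$ and $J=\lceil10/\delta\rceil$. Let
$$\Psi_0:=1,\qquad\Psi_j(y):=\prod_{i=1}^j\chi(\xi_{k_i}(y)),\qquad F_j:=\Psi_{j-1}-\Psi_j\ge0 .$$
Then $1=\Psi_J+\sum_{j\le J}F_j$.

Fix $j\le J$ and $y$, and let $\varphi=\varphi^y_{k_j}$. By (2.4), (2.6) and (2.7),
$$\partial_\varphi W_y\ge\beta(1-\gamma)W_y-\beta q(y)^{-\gamma}\big|\mathcal E_\varphi(v,p(\cdot,y))\big|.$$
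By Lemma 3.1(1), $\partial_\varphi\xi_{k_i}(y)=\operatorname{Cov}(\xi_{k_i}(y),\xi_{k_j}(y))=O(1/n)$, so $|\partial_\varphi F_j(y)|\le C/n$. Finally, $\xi_{k_j}(y)\le\beta_c+2\eta$ wherever $F_j(y)>0$. Integration by parts applied to $W_yF_j(y)$ thus gives
$$\eta\,\mathbf E[W_yF_j(y)]\le\beta\,\mathbf E\Big[F_j(y)\,q(y)^{-\gamma}\big|\mathcal E_\varphi(v,p(\cdot,y))\big|\Big]+\frac Cn\,\mathbf EW_y .$$

Sum over $y$. The support of $F_j$ lies in the set of Lemma 3.2, so (3.2) applies with $M=M_j$. Also $\|I\|_{L^2}\le Cn$, by (3.1) and (1.2). Cauchy–Schwarz yields
$$\mathbf E\sum_yW_yF_j(y)\le C\big(n\,t^{C_1\delta}\,\mathbf EW\big)^{1/2}+\frac Cn\,\mathbf EW. \tag{3.3}$$

*Step 3: conclusion.* The walk may stay put until time $\Gamma_1$, so
$$q(y)^{-1}\le1+2d\lambda^{-1}\max_{x\sim y}e^{\beta|h_x-h_y|}.$$
Hence $\|W\|_{L^2}\le t^2$ for large $t$. As $k_J\ge10n$, Lemma 3.1(1) and a union bound show that $\Psi_J$ vanishes on all of $\Lambda$ outside an event of probability $t^{-7}$. Therefore $\mathbf E\sum_yW_y\Psi_J(y)\le1$.

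Adding this to (3.3), summed over $j\le J$, we find
$$\mathbf EW\le1+C\big(nt^{C_1\delta}\,\mathbf EW\big)^{1/2}+\frac Cn\,\mathbf EW .$$
Thus $\mathbf EW\le Cnt^{C_1\delta}$ for large $t$. Since $C_1$ does not depend on $\delta$, the theorem follows. ∎

### 3.3. Proofs of the remaining landscape results

We first record two tools.

Let $0\le\varphi\le1$ be supported within distance $e^m$ of the origin. Let $F(y)$, $y\in\Lambda$, be functions of the field with $|F|\le1$, and put $\partial F(y):=\partial_{\varphi^y}F(y)$. Apply (2.5) to $p(y)\kappa(y)F(y)$ and sum over $y$. Lemma 2.3 and (2.8) give
$$\mathbf E\big[\xi(\varphi^{Y_1})(\kappa F)(Y_1)\big]=\beta\varphi(0)\,\mathbf E(\kappa F)(Y_1)-\beta\,\mathbf E\big[\varphi(Z)(\kappa F)(Y_2)\big]+\mathbf E(\kappa\,\partial F)(Y_1)+O(1/n), \tag{3.4}$$
where $Z:=Y_1-Y_2$ and the error is uniform in $\varphi$ and $F$.

The second tool compares the field with a lowered copy of itself.

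**Lemma 3.4.** *Let $\gamma\in[0,1)$ and $y\in\Lambda$, and let $0\le\varphi\le1$ be supported within distance $2e^m$ of $y$. For large $t$, all $b\in\mathbb R$ and all $0\le s\le n/(4\beta)$,*
$$\mathbf E\big[W_y;\ \kappa(y)>0,\ \xi(\varphi)\ge b\big]\le2\exp\Big(\beta(1-\gamma)s\varphi(y)-sb+\frac{s^2}2\operatorname{Var}\xi(\varphi)\Big)\,\mathbf EW_y .$$

*Proof.* Let primes refer to the field $h-s\varphi$, and suppose that $\kappa(y)>0$. We have $e^{-\beta s}c_e\le c'_e\le c_e$, so $\rho'(y)\le e^{\beta s}t^{-1/3}\le1/2$.

The rates out of vertices not in $B_y$ are unchanged. So is, therefore, the probability of reaching $B_y$ before time $\Gamma_1$, and this probability is at least $\psi_y(0)$. By Lemma 2.3, $\psi'_y(0)\ge\psi_y(0)/2$. By (2.7), $q'(y)\ge e^{-\beta s\varphi(y)}q(y)$. Since $W_y=\psi_y(0)q(y)^{1-\gamma}$, we obtain
$$W_y'\ge\tfrac12e^{-\beta(1-\gamma)s\varphi(y)}W_y .$$
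Insert this into the identity $\mathbf EW_y=\mathbf E[W'_y\,e^{s\xi(\varphi)-s^2\operatorname{Var}\xi(\varphi)/2}]$, which follows from (2.5). ∎

*Proof of Theorem 1.5.* By Lemma 3.1(1), $\max_{y\in\Lambda}|\xi_k(y)|$ is bounded in $L^2$. It is thus enough to prove convergence in probability.

For the upper bound, take $0<\eta<\min(1,\beta-\beta_c)$ and define $\gamma$ by $\beta(1-\gamma)=\beta_c+\eta$. Use Lemma 3.4 with $\varphi=\varphi_k^y$, $b=\beta_c+2\eta$ and $s=\eta k$, and sum over $y$. As $W_y\ge p(y)$, Theorem 1.4 gives
$$\mathbf P\big(\kappa(Y_1)>0,\ \xi_k(Y_1)\ge\beta_c+2\eta\big)\le e^{-(\eta^2/2-o(1))k}\,t^{o(1)}\to0 .$$
By Remark 2.5, $\kappa(Y_1)=1$ w.h.p.

For the lower bound we prove the following, for every $\beta>0$. For each $\eta>0$ there is $c>0$ such that
$$\text{w.h.p., every }y\in\Lambda\text{ with }\xi_k(y)\le\beta_c-2\eta\text{ has }q(y)\le t^{-c}. \tag{3.5}$$
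By (2.9) we may assume that $\rho(y)\le1/2$. Take $x$ from Lemma 3.3. By (2.4) and Lemma 2.3,
$$1\ge p(y,x)=\frac{\pi_x}{\pi_y}\psi_y(x)q(y)\ge\tfrac12e^{\beta\eta k}q(y),$$
which proves (3.5). Finally, $\mathbf P(q(Y_1)\le t^{-c})\to0$ by Theorem 1.4. ∎

*Proof of Theorem 1.6.* We show that a vertex which is steep on a bounded scale stays steep up to scale $m$, where Theorem 1.5 forbids it.

Fix $\eta\in(0,1)$, put $b=\beta_c+\eta$, and choose $\delta>0$ with $d(1+\delta)<b^2/2$. Let $K$ be a large integer. We write $o_K(1)$ for quantities that vanish when $t\to\infty$ and then $K\to\infty$.

*Step 1: the scales.* Let $D(k):=\mathbf E[1-\varphi_k(Z);\,|Z|<e^k]$. By (1.5), for each $z$ the sum of $(1-\varphi_k(z))\mathbf 1_{\{|z|<e^k\}}$ over $k\in\{K,2K,4K,\dots,2^KK\}$ is at most $4$. Hence for every $t$ there is $k_0$ in this set with $D(k_0)\le4/K$.

For large $t$, choose $k_0<k_1<\dots<k_J=m$ with all ratios $k_{j+1}/k_j$ in $[1+\delta/2,1+\delta]$. Put
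$$\phi_j:=\varphi_{k_{j+1}}-\varphi_{k_j},\qquad\Delta_j(y):=\xi_{k_{j+1}}(y)-\xi_{k_j}(y),\qquad\Psi_j(y):=\prod_{i=0}^j\chi(\xi_{k_i}(y)).$$
Note that $\phi_j\ge0$, $\phi_j(0)=0$ and $\sum_j\phi_j\le1-\varphi_{k_0}$.

*Step 2: no other steep vertex is near the walk.* Let $i<J$ and $e^{k_i}\le|x-y|<e^{k_{i+1}}$. Apply Lemma 3.4 with $\gamma=0$, $s=bk_i$ and $\varphi=\varphi^x_{k_i}$, which vanishes at $y$. Summing over $x$ and $y$,
$$\mathbf P\big(\kappa(Y_1)>0,\ e^{k_i}\le|Z|<e^{k_{i+1}},\ \xi_{k_i}(Y_2)\ge b\big)\le Ce^{dk_{i+1}}e^{-(b^2/2-o(1))k_i}\le Ce^{-ck_i}.$$
If $e^{k_i}\le|Z|<e^{k_{i+1}}$, then $\phi_j(Z)=0$ for $j<i$. For $j\ge i$, $\Psi_j(Y_2)>0$ forces $\xi_{k_i}(Y_2)\ge b$. If $|Z|\ge e^m$, then all $\phi_j(Z)$ vanish. Therefore
$$\sum_{j<J}\mathbf E\big[\phi_j(Z)\Psi_j(Y_2)\big]\le D(k_0)+\mathbf P(\kappa(Y_1)=0)+C\sum_ie^{-ck_i}=o_K(1). \tag{3.6}$$

*Step 3: steepness persists.* Use (3.4) with $\varphi=\phi_j$ and $F=\Psi_j\tanh(\sqrt{k_j}\,\Delta_j)$. By Lemma 3.1(1) and Cauchy–Schwarz,
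$$|\partial F|\le\sqrt{k_j}\operatorname{Var}\Delta_j+C\sum_{i\le j}|\operatorname{Cov}(\xi_{k_i},\Delta_j)|\le Ck_j^{-1/2}.$$
Since $|u|\le u\tanh u+1$, we get
$$\mathbf E\big(\kappa\Psi_j|\Delta_j|\big)(Y_1)\le\beta\,\mathbf E\big[\phi_j(Z)\Psi_j(Y_2)\big]+Ck_j^{-1/2}.$$
By (3.6), the sum of the left side over $j<J$ is $o_K(1)$.

Suppose that $\xi_{k_0}(y)\ge\beta_c+3\eta$ and $\xi_m(y)<\beta_c+2\eta$. Let $j^*$ be the first index with $\xi_{k_{j^*}}(y)<\beta_c+2\eta$. Then $\Psi_j(y)=1$ for $j<j^*$, so $\sum_j\Psi_j(y)|\Delta_j(y)|\ge\eta$. Markov's inequality and Theorem 1.5 now give
$$\mathbf P\big(\xi_{k_0}(Y_1)\ge\beta_c+3\eta\big)=o_K(1).$$
Lemma 3.4 with $\gamma=0$ and $s=1$ gives $\mathbf P(\kappa(Y_1)>0,\ \xi_{k_0}(Y_1)\ge u)\le Ce^{-u}$, uniformly in $k_0$. Consequently,
$$\mathbf E(\kappa\,\xi_{k_0})(Y_1)\le\beta_c+3\eta+o_K(1). \tag{3.7}$$

*Step 4: isolation.* Use (3.4) with $\varphi=\varphi_m-\varphi_{k_0}$ and $F=1$. By (3.7), Theorem 1.5 and Remark 2.5,
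$$\beta\,\mathbf E(\varphi_m-\varphi_{k_0})(Z)\le3\eta+o_K(1).$$
By (1.5), for large $t$ the integrand is at least $1/3$ when $e^{2^KK}\le|Z|\le e^{m/2}$. As $\eta$ is arbitrary, (1.6) follows.

*Step 5: depth.* Let $F(y)=F_0(L^{-1}\log q(y))$, where $F_0:\mathbb R\to[0,1]$ is smooth, equals $1$ on $(-\infty,-2]$ and vanishes on $[-1,\infty)$. By (2.7), $|\partial F|\le C/L$. Using (3.4) with $\varphi=\varphi_{m/2}$, and Theorem 1.5,
$$(\beta-\beta_c)\,\mathbf EF(Y_1)\le\beta\,\mathbf E\big[F(Y_2);\,|Z|<R\big]+\beta\,\mathbf P\big(R\le|Z|\le e^{m/2}\big)+\frac CL+o(1).$$
Where $F(y)>0$ we have $p(x,y)\le q(y)\le e^{-L}$. So the first term on the right is at most $CR^de^{-L}$. Let $t\to\infty$, then $L\to\infty$, then $R\to\infty$. This shows that $\limsup_t\mathbf P(q(Y_1)\le e^{-2L})\to0$ as $L\to\infty$. ∎

*Proof of Theorem 1.7.* Let $\gamma\in(0,1)$, and use (3.4) with $\varphi=\varphi_m$ and $F=q^\gamma$. By (3.5) and the $L^2$ bound on $\max_y|\xi_m(y)|$, the left side is at least $\beta_c\mathbf E(\kappa q^\gamma)(Y_1)-o(1)$.

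On the right, $\partial F\le\beta\gamma$ by (2.7). Restricting to the event $Y_2=Y_1$ gives
$$\mathbf E[\varphi_m(Z)(\kappa F)(Y_2)]\ge\mathbf E(\kappa q^{1+\gamma})(Y_1).$$
Since $\beta\le\beta_c$, it follows that $\mathbf E(\kappa q^{1+\gamma})(Y_1)\le\gamma+o(1)$. By (2.9), $\limsup_t\mathbf Eq(Y_1)^2\le\gamma$. Now let $\gamma\downarrow0$. ∎

## 4. Local estimates for the field

### 4.1. Covariances

The map $h_x-h_y\mapsto e^{i\omega\cdot x}-e^{i\omega\cdot y}$ extends to an isometry from the Gaussian space of $h$ onto $\{u\in L^2(f\,d\omega):u(-\omega)=\overline{u(\omega)}\}$. It is onto by uniqueness of Fourier coefficients. We define $\xi(\varphi)$ as the preimage of $(2\pi)^{-d}f(\omega)^{-1}\sum_x\varphi(x)e^{i\omega\cdot x}$. Fourier inversion shows that it has the required covariances.

*Proof of Lemma 3.1 and of (1.2).* The Fourier transform $\hat\zeta$ is a radial Schwartz function. Set
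$$\Theta(u):=s_d(2\pi)^{-d}\int_0^u\sigma^{d-1}\hat\zeta(\sigma)\,d\sigma .$$
Then $\Theta(u)=O(u^d)$. Since $\zeta(0)=1$, also $1-\Theta(u)=O(1/u)$. By Poisson summation, uniformly on $[-\pi,\pi]^d$,
$$k\sum_x\varphi_k(x)e^{i\omega\cdot x}=\int_0^ke^{ds}\hat\zeta(e^s|\omega|)\,ds+O(1)=\frac{(2\pi)^d}{s_d|\omega|^d}\Theta(e^k|\omega|)+O(1).$$
So $k\xi_k(y)$ corresponds to $e^{i\omega\cdot y}\big(\Theta(e^k|\omega|)+O(|\omega|^d)\big)/(s_d|\omega|^df(\omega))$. Let $h^k_y$ correspond to $e^{i\omega\cdot y}\mathbf 1_{\{|\omega|\ge e^{-k}\}}$. By (1.1),
$$\operatorname{Var}\big(k\xi_k(y)-h^k_y\big)=o(k),\qquad\operatorname{Cov}(h^k_x,h^k_y)=\int_{e^{-k}}^1j(u|x-y|)\frac{du}u+o(k),$$
where $j(u)$ is the mean of $\cos(u\sigma_1)$ over unit vectors $\sigma$.

The last integral equals $k$ if $x=y$. It is bounded if $|x-y|\ge ce^k$, because $\int_c^\infty j(u)\,du/u$ converges. This gives (1) and (2). For $|x-y|\le e^k$,
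$$\operatorname{Var}\big(h_x-h_y-h^k_x+h^k_y\big)\le\int_{|\omega|<e^{-k}}|\omega|^2|x-y|^2f(\omega)\,d\omega=O(1).$$
This gives (3). Taking $k=\log|x-y|$ also gives (1.2). ∎

### 4.2. Steep vertices and high vertices

*Proof of Lemma 3.2.* Let $b=\beta_c+\eta$ and $S_i:=\{y\in\Lambda:\xi_{k_i}(y)\ge b\}$. Choose $i_0=i_0(d,\eta)$ with $d(1+1/i_0)<b^2/2$.

Let $i\ge i_0$ and fix an integer $M$. For $M$ points at mutual distances at least $e^{k_i}$, the sum of their slopes on scale $k_i$ has variance $(M+o(1))/k_i$, by Lemma 3.1. The probability that $S_i$ contains $M$ such points inside one ball of radius $2e^{k_{i+1}}$ is thus at most
$$C|\Lambda|\,e^{dMk_{i+1}}\,e^{-(Mb^2/2-o(1))k_i}.$$
For $M$ large, this is at most $|\Lambda|^{-2}$.

Outside these events, for each $i_0\le i<j$, the part of $S_i$ in any ball of radius $2e^{k_{i+1}}$ is covered by $M$ balls of radius $e^{k_i}$. Applying this for $i=j-1,\dots,i_0$ in turn gives $M_j\le CM^je^{dk_{i_0}}$. For $j\le i_0$ this bound is trivial. Since always $M_j\le|\Lambda|$, the lemma holds with $C_1=di_0$. ∎

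*Proof of Lemma 3.3.* *Step 1.* We claim that for cubes $Q$ of side $\ell\to\infty$,
$$\mathbf E\max_Qh\ge(\beta_c-o(1))\log\ell. \tag{4.1}$$
Fix $\eta'\in(0,1)$ and a large even $L$, and let $i_1=\lfloor\log\ell/\log L\rfloor$. Consider the points $\sum_{i=i_0}^{i_1-1}a_iL^i$ with $a_i\in\{0,2,\dots,L-2\}^d$. A translate of this set lies in $Q$.

If the highest index at which two of these points differ is $i$, they are at least $L^i$ apart. By (1.2), for $i_0$ large and fixed, the increment of $h$ between them has variance at least $2(1-\eta')(i+1-i_0)\log L$. This is the corresponding variance for a branching random walk with $i_1-i_0$ generations, $B=(L/2)^d$ children per vertex, and centered Gaussian steps of variance $\sigma^2=(1-\eta')\log L$.

The expected maximum of such a walk, divided by the number of generations, tends to $\sigma\sqrt{2\log B}$; see [20]. The Sudakov–Fernique inequality gives (4.1) on letting $L\to\infty$ and $\eta'\downarrow0$.

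*Step 2.* Fix $M$. For $y\in\Lambda$ choose cubes $Q_1,\dots,Q_M\subset\Lambda$ inside the ball of radius $e^k$ around $y$, with sides and mutual distances at least $c_Me^k$. Let
$$H:=\frac1M\sum_{i=1}^M\max_{x\in Q_i}\xi_k(x).$$
The maximum of $Ce^{dk}$ centered Gaussian variables of variance $o(k)$ has mean $o(k)$. So (4.1) and Lemma 3.1(3) give $\mathbf EH\ge\beta_c-o(1)$.

The variable $H$ is the maximum of a Gaussian process indexed by $Q_1\times\dots\times Q_M$. By Lemma 3.1, the variances of this process are at most $(M^{-1}+o(1))/k$. The Borell–TIS inequality gives, for large $t$,
$$\mathbf P(H<\beta_c-\eta/2)\le e^{-\eta^2Mk/10}.$$
For $M$ large this is $o(1/|\Lambda|)$. Hence, w.h.p., every $y\in\Lambda$ has some $x\in\Lambda$ within distance $e^k$ with $\xi_k(x)\ge\beta_c-\eta/2$.

Finally, Lemma 3.1(3) and a union bound show that w.h.p. $h_x-h_y\ge k(\xi_k(x)-\xi_k(y)-\eta/2)$ for all $x,y\in\Lambda$ with $|x-y|\le e^k$. ∎

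## Appendix A. Random walk estimates

*Proof of Lemma 2.3.* For a lattice edge $e=\{z,z'\}$, let $u:=G(\cdot,z)-G(\cdot,z')$. Then $u(z)\ge0\ge u(z')$, and
$$u(z)-u(z')=\mathcal E(u,u)\ge c_e\big(u(z)-u(z')\big)^2 .$$
Hence $|u|\le1/c_e$ at both endpoints. Off the endpoints, $u$ is harmonic for the walk killed at time $\Gamma_1$. Therefore, for every $x$,
$$|\nabla_eG(x,\cdot)|=|u(x)|\le c_e^{-1}\max\big(\psi_z(x),\psi_{z'}(x)\big). \tag{A.1}$$

Take $x=y$ and sum (A.1) along a path in $B_y$. This gives $\psi_y\ge1-\rho(y)\ge1/2$ on $B_y$. Hence $\psi_z(x)\le2\psi_y(x)$ for all $z\in B_y$ and all $x$. Using (A.1) again,
$$\sum_{e\subset B_y}c_e|\nabla_eG(x,\cdot)|\,|\nabla_eG(x',\cdot)|\le4\rho(y)\,\psi_y(x)\,G(y,x')\le4\rho(y)\,G(x,x').$$

Now differentiate $p(x,x')=\lambda\pi_{x'}G(x,x')$ using (2.6). The factor $\pi_{x'}$ contributes $\beta\varphi(x')p(x,x')$. The ground edges contribute $-\beta\sum_z\varphi(z)p(x,z)p(z,x')$. All lattice edges with $\varphi_e\ne0$ lie in $B_y$, and the last display bounds their contribution. ∎

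*Proof of Lemma 2.4.* Let $u(s):=P_s(y,y)$ and $q=q(y)$. By reversibility, $u$ is the Laplace transform of a probability measure on $[0,\infty)$. It is therefore non-increasing and convex, and $u(s)\ge u(s_0)^{s/s_0}$ for $s\ge s_0$. Since $q=\mathbf Eu(\Gamma_1)\le\lambda s_0+u(s_0)$, the choice $s_0=q/(2\lambda)$ gives the first bound.

For the second, decompose at the last exit from $y$. For $x\ne y$,
$$P_s(y,x)=\int_0^su(\sigma)\,\nu_{s-\sigma}(x)\,d\sigma .$$
Here $\nu_\tau(x)$ is the sum, over neighbors $z$ of $y$, of the rate from $y$ to $z$ times the probability that the walk from $z$ is at $x$ at time $\tau$ without having hit $y$. The total mass $|\nu_\tau|$ is non-increasing in $\tau$, and $\int_0^su(\sigma)|\nu_{s-\sigma}|\,d\sigma\le1$. Hence
$$\int_0^s|\nu_\tau|\,d\tau\le\frac1{u(s)},\qquad|\nu_{s/2}|\le\frac2{s\,u(s)}.$$

Put $\Delta=s'-s$. Then $P_{s'}(y,x)\ge\int_0^su(\sigma+\Delta)\nu_{s-\sigma}(x)\,d\sigma$. The total variation distance is thus at most
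$$u(s)-u(s')+\int_0^s\big(u(\sigma)-u(\sigma+\Delta)\big)|\nu_{s-\sigma}|\,d\sigma .$$
By convexity, $u(\sigma)-u(\sigma+\Delta)\le\Delta/\sigma$. So the first term is at most $\Delta/s$, and the integral over $[s/2,s]$ is at most $2\Delta/(s\,u(s))$. Since $\int_0^{s/2}(u(\sigma)-u(\sigma+\Delta))\,d\sigma\le\Delta$, the integral over $[0,s/2]$ is at most $\Delta|\nu_{s/2}|$. Adding the three bounds completes the proof. ∎
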